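\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,indentfirst,natbib}
\def\d{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\id}{\mathrm{I}}
\newcommand{\co}{\mathrm{co}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Extreme Negative Dependence and Optimal Stability\\ of the Brunn--Minkowski Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
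\maketitle

\begin{abstract}
We determine the optimal constant in the linear stability of the Brunn--Minkowski inequality, for every dimension $d\ge2$ and every weight $t\in(0,1)$. If $A$ and $B$ have volume one and $|tA+(1-t)B|=1+\delta$, then $|\co(A)\setminus A|\le(1+o(1))\delta/(t\gamma_d(t))$ as $\delta\to0$, where $\gamma_d(t)$ is an explicit finite sum that cannot be improved. This proves the dependence on $t$ conjectured by Figalli, van Hintum and Tiba, and shows that the best constant for $A=B$ and $t=1/2$ is $2^d/d$. The main tool is a coupling on a simplex that resembles the two-point rounding rule behind extremely negatively dependent sequences. The same coupling proves, in all dimensions, the sup-convolution inequalities conjectured by van Hintum, Spink and Tiba.

\textbf{Key-words}: Brunn--Minkowski inequality; stability; sup-convolution; joint mixability; extreme negative dependence.
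\end{abstract}

\section{Introduction}

For compact sets $A,B\subset\R^d$ of the same positive volume and a weight $t\in(0,1)$, put
$$\delta=\frac{|tA+(1-t)B|}{|A|}-1\quad\mbox{and}\quad \omega(A)=\frac{|\co(A)\setminus A|}{|A|},$$
where $\co(A)$ is the convex hull of $A$. The following two facts are known.
\begin{itemize}
\item[\textbf{(a)}] We always have $\delta\ge0$ (the Brunn--Minkowski inequality).
\item[\textbf{(b)}] For $\tau\in(0,1/2]$ and $\epsilon>0$ there is $\delta_0=\delta_0(d,\tau,\epsilon)>0$ with the following property. If $t\in[\tau,1-\tau]$ and $\delta\le\delta_0$, then some convex set of volume at most $(1+\epsilon)|A|$ contains $A$ and a translate of $B$ (\citealp{C12}; \citealp{FJ17}).
\end{itemize}
Thus $\omega(A)$ and $\omega(B)$ are small when $\delta$ is small. Two questions ask how small they must be.
\begin{itemize}
\item[\textbf{(c1)}] For $t\le1/2$ and $\delta$ small in terms of $d$ and $t$, do we have $\omega(A)\le c_d\,t^{-1}\delta$ and $\omega(B)\le c_d\,t^{1-d}\delta$, with $c_d$ depending only on $d$?
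\item[\textbf{(c2)}] What is the largest $\kappa=\kappa(d,t)$ such that $\delta\ge(\kappa-o(1))\,\omega(A)$ as $\delta\to0$?
\end{itemize}

We answer both questions for every $d\ge2$. The answer to \textbf{(c2)} is $\kappa=t\gamma_d(t)$, where
\begin{equation}\label{gamma}
\gamma_d(t)=d\sum_{i\ge1}\left[(1-it)_+^{d-1}-\Big(1-\frac{it}{1-t}\Big)_+^{d-1}\right],
\end{equation}
and it follows that \textbf{(c1)} holds with $c_d=2^d/d$.

These questions were first studied for $A=B$. \cite{FJ15} bounded $\omega(A)$ by a power of $\delta$, and \cite{FJ21} obtained a linear bound for $d\le3$. \cite{HST22} proved $\omega(A)\le C_d\tau^{-1}\delta$ for all $d$, all $t\in[\tau,1-\tau]$ and small $\delta$, with $C_d=e^{O(d\log d)}$. They also showed that $C_d\ge2^{d-1}/d$, and left the gap open. For distinct sets, a linear bound was proved in the plane by \cite{HST24} and in all dimensions by \cite{FHT23}. The constant in the latter paper is a large negative power of $t$, and \textbf{(c1)} is conjectured there. To our knowledge, \textbf{(c1)} and \textbf{(c2)} have remained open in general. Our proof uses only \textbf{(a)} and \textbf{(b)} from this literature, so it also gives a new proof of the linear bound.

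When the sets are regions below graphs, \textbf{(c2)} leads to a question about functions:
\begin{itemize}
\item[\textbf{(A)}] by how much does sup-convolution increase the integral of a function on a convex body in $\R^k$, compared with passing to its concave envelope?
\end{itemize}
\cite{HST23} answered \textbf{(A)} for $k\le3$ and conjectured the sharp constants for all $k$. They cut a simplex into hypersimplices and reduced the problem to writing a uniform point of a hypersimplex as a sum of uniform points of a simplex. We prove their conjectured inequalities, and extend the one for two functions to unequal weights.

Our coupling resembles the construction of extremely negatively dependent (END) sequences by \cite{WW15}. They split a distribution into two-point pieces. In a piece whose upper point has weight $u$, a rotation by $u$ selects that point $\lfloor nu\rfloor$ or $\lfloor nu\rfloor+1$ times in $n$ steps, so the sum differs from its mean by a bounded residual. Here the pieces are simplices with vertices in $A$, and the integer parts count how often each vertex is used. For a sharp constant it is not enough to bound the residual. We control its distribution exactly, using the joint mixability of slices of a cube. For lattice cubes this mixability is due to \cite{KL26}, who applied it to sum-free sets.

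Section 2 constructs the coupling, evaluates $\gamma_d$ and answers \textbf{(A)}. Section 3 answers \textbf{(c1)} and \textbf{(c2)}, first on a simplex and then in general. Section 4 lists what remains open.

\section{Rounding with a Mixable Residual}

Let $\Delta_j=\{x\in[0,\infty)^j:x_1+\cdots+x_j=1\}$, with vertices $e_1,\ldots,e_j$. For $x\in[0,\infty)^j$ put $L(x)=\lfloor x_1\rfloor+\cdots+\lfloor x_j\rfloor$. If $j\ge2$ and $X$ is uniform on $\Delta_j$, then $\p(X_1\ge u)=(1-u)^{j-1}$ for $u\in[0,1]$. Hence
\begin{equation}\label{G}
G_j(s):=\E[L(sX)]=j\sum_{i\ge1}(1-i/s)_+^{j-1},\qquad s>0.
\end{equation}

\subsection{Main results}

\begin{definition}
For $j\ge2$ and $t\in(0,1)$, the \emph{vertex rate} is $\gamma_j(t)=G_j(1/t)-G_j(1/t-1)$. We also put $\gamma_1(t)=1$.
\end{definition}

This agrees with \eqref{gamma}, and $\gamma_j$ is continuous on $(0,1)$. The next theorem explains the name.

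\begin{theorem}\label{coupling}
Let $j\ge2$ and $t\in(0,1)$. There exist random vectors $Y,Z$ in $\Delta_j$ and an event $E$ of probability $\gamma_j(t)$ such that
\begin{enumerate}[(i)]
\item $Z$ and $tY+(1-t)Z$ are both uniform on $\Delta_j$;
\item $Y$ is a vertex on $E$, and $Y$ is uniform on $\Delta_j$ conditionally on $E^c$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $0<r<j$, let $\sigma_r$ be the uniform distribution on the slice $\{x\in[0,1]^j:x_1+\cdots+x_j=r\}$. The residual is handled by the following lemma, a continuous form of the mixability result of \cite{KL26}. We include a short proof.

\begin{lemma}\label{slices}
For $0<r<j-1$ there exist $R\sim\sigma_r$ and $Y\sim\sigma_1$ such that $R+Y\sim\sigma_{r+1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{slices}]
Consider the $3\times j$ matrices with entries in $[0,1]$, column sums $1$, and row sums $r$, $1$ and $j-r-1$. The matrix with constant rows is one of them. It suffices to find a random such matrix in which each row is uniform on its slice, since the first two rows add up to $(1,\ldots,1)$ minus the third.

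We run a Markov chain on these matrices. Choose two columns uniformly at random. Let $a_i$ be the sum of their entries in row $i$, and let $\ell(a)=\min\{a,2-a\}$. Since $a_1+a_2+a_3=2$, the numbers $\ell(a_i)$ satisfy the triangle inequalities. So there are $w_1,w_2,w_3\in\R^3$ with lengths $\ell(a_i)$ and sum zero. Take a fresh uniform point $\Theta$ of the unit sphere, and replace the two entries in row $i$ by
$$\tfrac12(a_i+\langle w_i,\Theta\rangle)\quad\mbox{and}\quad\tfrac12(a_i-\langle w_i,\Theta\rangle).$$
All the constraints are preserved, and $\langle w_i,\Theta\rangle$ is uniform on $[-\ell(a_i),\ell(a_i)]$.

Each row is therefore a Markov chain by itself. It replaces a random pair of entries with sum $a$ by $(a\pm\ell(a)V)/2$, where $V$ is uniform on $[-1,1]$. This leaves the uniform distribution on its slice invariant. Run two copies $x,x'$ of the row chain with the same pairs and the same $V$. Both new entries are nondecreasing in $a$, so after an update the chosen pair contributes $|a-a'|$ to $\|x-x'\|_1$. Thus this distance never increases. As $x-x'$ has sum zero, it has an entry at least $\|x-x'\|_1/(2j)$ and an entry at most $-\|x-x'\|_1/(2j)$. Updating that pair reduces the distance by at least $\|x-x'\|_1/j$.

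The expected distance thus decays geometrically, and each row converges in distribution to the uniform law on its slice. Any subsequential weak limit of the law of the matrix has the required properties.
\end{proof}

We return to the theorem and put $s=1/t$. Let $X$ be uniform on $s\Delta_j$, and write $X=N+R$, where $N$ is the vector of integer parts. Put $J=L(X)$. Given $J=m$, the vectors $N$ and $R$ are independent, $N$ is uniform on the nonnegative integer vectors with sum $m$, and $R\sim\sigma_{s-m}$. Moreover,
$$\p(J=m)\propto\binom{m+j-1}{j-1}v(s-m),$$
where $v(r)$ is the $(j-1)$-dimensional volume of the slice at level $r$. Define $X',N',R',J'$ in the same way for $(s-1)\Delta_j$.

By scaling, $J'$ is stochastically smaller than $J$. On the other hand,
$$\p(J'+1=m)\propto\binom{m+j-2}{j-1}v(s-m)\propto\frac m{m+j-1}\,\p(J=m).$$
The factor $m/(m+j-1)$ is increasing, so $J$ is stochastically smaller than $J'+1$. Generating $J$ and $J'$ from a common quantile gives $J'\le J\le J'+1$. By \eqref{G}, the event $E=\{J=J'+1\}$ has probability $\E[J]-\E[J']=\gamma_j(t)$.

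Given $(J,J')$, we couple the remaining variables as follows, keeping the integer parts independent of the residuals.
\begin{itemize}
\item On $E$, the two residuals have the same distribution, and we take $R=R'$. We take $N=N'+e_i$ with conditional probability $(N_i'+1)/(J'+j)$. This is one step of P\'olya's urn, so $N$ is uniform on the vectors with sum $J$.
\item On $E^c$, we take $N=N'$, and use Lemma \ref{slices} to arrange that $R-R'\sim\sigma_1$.
\end{itemize}
Since $\sigma_1$ is the uniform distribution on $\Delta_j$, the vectors $Y=X-X'$ and $Z=X'/(s-1)$ satisfy (ii). Also $tY+(1-t)Z=X/s$, which gives (i).
\end{proof}

\begin{remark}
Let $u$ be one coordinate of a uniform point of $\Delta_j$, and let $s=1/t$. Then
\begin{equation}\label{rotation}
\gamma_j(t)=j\,\E\big[\lfloor su\rfloor-\lfloor(s-1)u\rfloor\big]=j\,\p\big(su-\lfloor su\rfloor<u\big).
\end{equation}
For integer $s$, the last event is the rule by which the END sequence of \cite{WW15}, started at phase zero, selects its upper point at step $s$.
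\end{remark}

\subsection{Examples}

\begin{example}\label{ex1}
If $t\ge1/2$, only one term of \eqref{gamma} is nonzero, and $\gamma_j(t)=j(1-t)^{j-1}$.
\end{example}

\begin{example}\label{ex2}
Let $s=1/t\ge2$, let $\theta=s-\lfloor s\rfloor$, and let $b(\theta)=\theta(\theta-\frac12)(\theta-1)$. Summing \eqref{G} gives
$$G_2(s)=s-1+\frac{\theta(1-\theta)}s,\qquad G_3(s)=s-\frac32+\frac1{2s}-\frac{b(\theta)}{s^2},$$
and the same formulas hold with $s-1$ in place of $s$. Therefore
$$\gamma_2(t)=1-\frac{\theta(1-\theta)}{s(s-1)},\qquad
\gamma_3(t)=1-\frac1{2s(s-1)}+b(\theta)\Big(\frac1{(s-1)^2}-\frac1{s^2}\Big).$$
\end{example}

\begin{proposition}\label{lower}
For $t\le1/2$ we have $\gamma_2(t)\ge7/8$, and $\gamma_j(t)\ge j2^{1-j}$ for all $j\ge3$.
\end{proposition}

\begin{proof}
The first bound is immediate from Example \ref{ex2}. If $\theta\le1/2$, then $b(\theta)\ge0$ and $\gamma_3(t)\ge3/4$. If $\theta>1/2$, then $s>5/2$ and $b(\theta)\ge-1/20$, so $\gamma_3(t)\ge1-2/15-1/20>3/4$. This settles $j=3$.

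Put $\varphi(u)=\lfloor su\rfloor-\lfloor(s-1)u\rfloor\in\{0,1\}$. By \eqref{rotation},
$$\frac{2^{j-2}}{j(j-1)}\big(\gamma_j(t)-j2^{1-j}\big)=\int_0^1\big(\varphi(u)-\id_{\{u\ge1/2\}}\big)(2-2u)^{j-2}\,\d u.$$
The first factor of the integrand is nonnegative where $2-2u>1$ and nonpositive elsewhere. Hence the integral is nondecreasing in $j$.
\end{proof}

\subsection{Vertex rates and sup-convolution}

Let $f,g$ be bounded Borel functions on a convex body $K\subset\R^k$, $k\ge1$, and let $\co f$ be the least concave majorant of $f$. With all points ranging over $K$, define
\begin{align*}
(f*_tg)(x)&=\sup\{tf(y)+(1-t)g(z):ty+(1-t)z=x\},\\
f^{*n}(x)&=\sup\Big\{\frac1n\sum_{i=1}^nf(y_i):\frac1n\sum_{i=1}^ny_i=x\Big\}.
\end{align*}
These functions are Lebesgue measurable, because their strict superlevel sets are analytic.

\begin{theorem}\label{functions}
For $t\in(0,1)$ and $n\ge2$,
\begin{align}
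\int_K\big(f*_tg-tf-(1-t)g\big)&\ge t\gamma_{k+1}(t)\int_K(\co f-f),\label{two}\\
\int_K(f^{*n}-f)&\ge\frac{k+1}{n^{k+1}}\big(1^k+\cdots+(n-1)^k\big)\int_K(\co f-f).\label{many}
\end{align}
Both constants are optimal.
\end{theorem}

\begin{proof}
Choose a dense sequence in the graph of $f$. Its first $N$ points have a least concave majorant $\phi$, defined on a polytope $P\subset K$. As $N\to\infty$, the polytopes exhaust the interior of $K$, and $\phi$ increases there to $\co f$. The integrands on the left of \eqref{two} and \eqref{many} are nonnegative. So it suffices to prove the inequalities with integrals over $P$ and with $\phi$ in place of $\co f$.

Cut $P$ into simplices $T$ such that $\phi$ is affine on $T$ and equals $f$ at its vertices. Let $X$ be uniform on $T$, and transfer the coupling of Theorem \ref{coupling} to $T$. By (i), $\E[Y]=\E[X]$, so $\E[\phi(Y)]=\E[\phi(X)]$. By (ii),
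\begin{equation}\label{gain}
\E[f(Y)]=\E[f(X)]+\gamma_{k+1}(t)\,\E[(\phi-f)(X)].
\end{equation}
Also $\E[(f*_tg)(X)]\ge t\E[f(Y)]+(1-t)\E[g(X)]$. Summing over $T$ proves \eqref{two}.

For \eqref{many}, start with a uniform $Y_1$ and glue together the couplings for $t=1/2,\ldots,1/n$. This gives $Y_1,\ldots,Y_n$ whose average is uniform on $T$, and such that $Y_s$ satisfies \eqref{gain} with $t=1/s$ for $s\ge2$. The vertex rates add up to $G_{k+1}(n)$, and $G_{k+1}(n)/n$ is the constant in \eqref{many}.

For optimality, identify $K$ with $\Delta_{k+1}$, put $s=1/t$, and take
\begin{equation}\label{extremal}
f=\id_{\{e_1,\ldots,e_{k+1}\}},\qquad g(z)=\frac t{1-t}\,L((s-1)z).
\end{equation}
Then $\co f-f=1$ almost everywhere. If $x=ty+(1-t)z$, then $sx=y+(s-1)z$, and hence $f(y)+L((s-1)z)\le L(sx)$. Thus $(f*_tg)(x)\le tL(sx)$, and \eqref{G} shows that equality holds in \eqref{two}. In the same way $f^{*n}(x)\le L(nx)/n$, which gives equality in \eqref{many}.
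\end{proof}

\begin{remark}
Inequality \eqref{many} and the case $t=1/2$ of \eqref{two} are the inequalities that \cite{HST23} proved for $k\le3$. The reduction to a simplex and the example $f$ are theirs.
\end{remark}

\begin{corollary}\label{monotone}
For each $t$, the vertex rate $\gamma_j(t)$ is nonincreasing in $j$.
\end{corollary}

\begin{proof}
We have $\gamma_2(t)\le1$ because it is a probability. For $j\ge2$, extend the pair \eqref{extremal} on $\Delta_j$ to $\Delta_j\times[0,1]$, so that it does not depend on the last variable. Applying \eqref{two} with $k=j$ gives $\gamma_j(t)\ge\gamma_{j+1}(t)$.
\end{proof}

\section{Applications to the Brunn--Minkowski Inequality}

From now on $d\ge2$ and $\tau\in(0,1/2]$ are fixed. All $o(\cdot)$ and $O(\cdot)$ terms are uniform in $t\in[\tau,1-\tau]$ and in the sets involved. We use \textbf{(a)} also in its multiplicative form $|tA+(1-t)B|\ge|A|^t|B|^{1-t}$.

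\subsection{Bounds on a simplex}

The part of a simplex that is missing from $tA+(1-t)B$ may concentrate near faces of any dimension. We treat each face with a coupling along the face and with \textbf{(a)} across it.

\begin{lemma}\label{holes}
Let $T=\Delta_{d+1}$, with volume normalized by $|T|=1$. Let $A,B\subset T$ be compact, and suppose that $A$ contains every vertex of $T$ and $B$ meets every facet. Put $D=tA+(1-t)B$, $a=|T\setminus A|$, $b=|T\setminus B|$ and $h=|T\setminus D|$. Then, as $a+b\to0$,
\begin{align}
h&\le t(1-\gamma_d(t))\,a+(1-t)\,b+o(a+b),\label{h1}\\
h&\le2^da+(1-t)\big(1-(t/2)^{d-1}\big)\,b+o(a+b).\label{h2}
\end{align}
\end{lemma}

\begin{proof}
Fix $0<\rho<\tau/(2d+2)$, and let $C$ denote constants depending only on $d$ and $\tau$. We prove both bounds with error $C\rho(a+b)$, provided that $a+b$ is small in terms of $\rho$, $d$ and $\tau$.

\emph{Step 1: a gap between scales.} The set $H=T\setminus(A\cap B)$ contains $T\setminus D$ and has volume at most $a+b$. Put $\eta_0=1/(d+1)$ and $\eta_{l+1}=\rho\eta_l^d$. Let $W_l$ be the set of points of $T$ having a coordinate in $[\eta_{l+1},\eta_l)$. Each point lies in at most $d+1$ of these sets. So there is $l\le(d+1)/\rho$ with
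\begin{equation}\label{window}
|H\cap W_l|\le\rho(a+b).
\end{equation}
Write $\eta=\eta_l$, $\zeta=\eta_{l+1}$ and $\xi=\zeta/\tau$. Then $(d+1)\xi\le\eta/2$. For fixed $\rho$, these numbers have only finitely many possible values.

\emph{Step 2: fibres over a face.} Let $I$ be a set of $j$ coordinates, where $1\le j\le d$, and put $m=d+1-j$. Let $\Delta_I$ be the corresponding face. We represent $x\in T$ by the linear coordinates $(y,u)$, where
$$u=(x_i)_{i\notin I}\in\R^m,\qquad y=\Big(x_i+\frac1j\sum_{i'\notin I}x_{i'}\Big)_{i\in I}\in\Delta_I.$$
We scale Lebesgue measure on $\R^m$ so that volume on $T$ is its product with the uniform distribution on $\Delta_I$. The sets
$$N_I=\{x\in T:x_i\ge\xi\mbox{ for }i\in I,~x_i<\xi\mbox{ for }i\notin I\}$$
are disjoint. Hence $a_I=|N_I\setminus A|$ and $b_I=|N_I\setminus B|$ satisfy $\sum_Ia_I\le a$ and $\sum_Ib_I\le b$.

Let $Q=[0,\xi)^m$. Call $y\in\Delta_I$ \emph{admissible} if all its coordinates are at least $(d+1)\xi$. In that case $\{y\}\times Q\subset N_I$, and we put
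$$A_y=\{u\in Q:(y,u)\in A\},\qquad\alpha(y)=|Q\setminus A_y|.$$
Define $B_y$ and $\beta(y)$ likewise, and set $\alpha=\beta=0$ at the other points. The averages of $\alpha$ and $\beta$ over $\Delta_I$ are at most $a_I$ and $b_I$. For $x\in\Delta_I$ with all coordinates at least $\eta$, put
$$\chi_I(x)=|\{u\in[0,\zeta)^m:(x,u)\notin D\}|,$$
and set $\chi_I=0$ elsewhere.

Suppose that $x=ty+(1-t)z$ with $y$ and $z$ admissible. The fibre of $D$ over $x$ contains $tA_y+(1-t)B_z$. By \textbf{(a)},
$$\chi_I(x)\le|Q|\Big[1-\Big(1-\frac{\alpha(y)}{|Q|}\Big)^t\Big(1-\frac{\beta(z)}{|Q|}\Big)^{1-t}\Big].$$
This is always at most $\alpha(y)+\beta(z)$. Using $1-e^{-v}\le v$, we also get
\begin{equation}\label{fibre}
\chi_I(x)\le\frac{t\alpha(y)+(1-t)\beta(z)}{1-\rho}\qquad\mbox{if }\alpha(y),\beta(z)\le\rho|Q|.
\end{equation}

If all coordinates of $x$ are at least $\eta$, take $y=x+(1-t)w$ and $z=x-tw$, where $w$ is uniform among the vectors with sum zero and $\|w\|_\infty\le\eta/2$. Both points are admissible, and their densities are at most $C\eta^{-d}$. Averaging the bound $\alpha(y)+\beta(z)$ gives
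\begin{equation}\label{sup}
\sup\chi_I\le C\eta^{-d}(a+b).
\end{equation}
The same averaging in $T$ itself shows that, for small $a+b$, every point of $T$ with all coordinates at least $\eta$ belongs to $D$. A point of $T\setminus(D\cup W_l)$ therefore has between $1$ and $d$ coordinates that are at least $\eta$, and its other coordinates are below $\zeta$. By \eqref{window},
\begin{equation}\label{total}
h\le\rho(a+b)+\sum_I\E[\chi_I(X_I)],
\end{equation}
where $X_I$ is uniform on $\Delta_I$.

\emph{Step 3: the bound given by a coupling.} Suppose that $X_I=tY+(1-t)Z$ with $Y,Z\in\Delta_I$. Suppose also that each of $Y$ and $Z$ carries a random label, \emph{anchored} or \emph{free}, with these properties:
\begin{itemize}
\item $(Y,0)\in A$ when $Y$ is anchored, $(Z,0)\in B$ when $Z$ is anchored, and they are never both anchored;
\item the laws of $Y$ and $Z$, restricted to the events that they are free, are at most $p$ and $q$ times the uniform distribution, where $p,q\le4$.
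\end{itemize}
We claim that
\begin{equation}\label{transfer}
\E[\chi_I(X_I)]\le tp\,a_I+(1-t)q\,b_I+C\rho(a+b).
\end{equation}

Call an outcome \emph{bad} if a free variable is not admissible, or if $\alpha$ or $\beta$ exceeds $2^{-d}\rho|Q|$ at a free variable. By Markov's inequality, the probability of this is at most $C\xi+C(a+b)/(\rho\xi^m)$, which is at most $C\xi$ for small $a+b$. Since $\xi=\rho\eta^d/\tau$, it follows from \eqref{sup} that bad outcomes contribute at most $C\rho(a+b)$.

On the other outcomes, \eqref{fibre} applies if both variables are free. If $Y$ is anchored, the fibre of $D$ over $X_I$ contains $(1-t)B_Z$. As $[0,\zeta)^m\subset(1-t)Q$, this gives $\chi_I(X_I)\le(1-t)^m\beta(Z)\le(1-t)\beta(Z)$. Similarly, $\chi_I(X_I)\le t\alpha(Y)$ if $Z$ is anchored. Taking expectations proves \eqref{transfer}.

\emph{Step 4: proof of \eqref{h1}.} Use Theorem \ref{coupling} on each face, with $Y$ anchored on $E$ and $Z$ always free. When $j=1$, let $Y$ always be anchored. Then $q=1$, and $p=1-\gamma_j(t)\le1-\gamma_d(t)$ by Corollary \ref{monotone}. Now \eqref{total} and \eqref{transfer} give \eqref{h1}.

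\emph{Step 5: proof of \eqref{h2}.} Suppose first that $m\ge2$. Take $Y=Z=X_I$, both free, and put $\nu=1-t/2$. For admissible $x$, the set $A^*=2(A_x\cap\frac12Q)$ misses volume at most $2^m\alpha(x)$ in $Q$. The fibre of $D$ over $x$ contains
$$\nu\Big(\frac t{2\nu}A^*+\frac{1-t}\nu B_x\Big),$$
and $[0,\zeta)^m\subset\nu Q$. Outside the bad outcomes, the argument for \eqref{fibre} gives
$$\chi_I(x)\le\frac{\nu^{m-1}}{1-\rho}\big(2^{m-1}t\,\alpha(x)+(1-t)\beta(x)\big).$$
Since $\nu^{m-1}\le1-t/2$, we obtain
\begin{equation}\label{codim}
\E[\chi_I(X_I)]\le2^da_I+(1-t)(1-t/2)\,b_I+C\rho(a+b).
\end{equation}

Now suppose that $m=1$, so that $\Delta_I$ is a facet, of dimension $k=d-1$. Take a point of $B$ on this facet as the origin of $\Delta_I$. Write $X_I=SV$, where $V$ lies on the boundary of the facet, and $S$ is independent of $V$ with density $ks^{k-1}$ on $[0,1]$. We take $Y=S_1V$ and $Z=S_2V$. Given $(S,V)$, make a \emph{jump} with probability $\min\{1,(t/(2S))^{k-1}\}$, and put
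$$(S_1,S_2)=\begin{cases}
(S,S)&\mbox{if there is no jump},\\[1mm]
(S/t,\,0)&\mbox{if there is a jump and }S\le t,\\[1mm]
\Big(\dfrac{1+S}2,\ \dfrac{(2-t)S-t}{2(1-t)}\Big)&\mbox{if there is a jump and }S>t.
\end{cases}$$
In each case $tS_1+(1-t)S_2=S$. Label $Z$ anchored in the second case, and let all other labels be free.

The three cases contribute at most $1$, $1$ and $2$ times $ks^{k-1}$ to the density of $S_1$, so we may take $p=4$. A free $S_2$ always exceeds $t/2$. On $(t/2,1]$, the first case contributes $ks^{k-1}-k(t/2)^{k-1}$ to its density, and the third contributes at most $(1-t/2)k(t/2)^{k-1}$. The total is at most $(1-(t/2)^k)ks^{k-1}$, so we may take $q=1-(t/2)^{d-1}$. Combining \eqref{transfer} for the facets with \eqref{codim} and \eqref{total} proves \eqref{h2}.
\end{proof}

The purpose of \eqref{h2} is to absorb the error $o(b)$ in \eqref{h1}. This lets us remove all assumptions on the shape of $B$.

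\begin{proposition}\label{simplex}
Let $T\subset\R^d$ be a simplex, and let $A\subset T$ be a compact set containing its vertices. Let $B\subset\R^d$ be any compact set with $|B|=|A|$. Then, as $|T\setminus A|/|T|\to0$,
$$|tA+(1-t)B|-|A|\ge\big(t\gamma_d(t)-o(1)\big)\,|T\setminus A|.$$
\end{proposition}

\begin{proof}
The statement is affine invariant, so we may fix $T$ with $|T|=1$. Write $a=|T\setminus A|$, and let $e$ be the left-hand side. We may assume that $e\le a$. By \textbf{(b)}, a convex set of volume $1+o(1)$ contains $A$ and a translate of $B$. This set contains $T$, and hence lies in a dilate of $T$ with ratio $1+o(1)$.

Move each facet hyperplane of $T$ parallel to itself until it supports $B$. After translating $B$, we have $B=\lambda B_0$, where $B_0\subset T$ meets every facet and $\lambda=1+o(1)$. With $b=|T\setminus B_0|$, we have $\lambda^d(1-b)=1-a$, so $b=o(1)$.

Put $\mu=t+(1-t)\lambda$ and $t'=t/\mu=t+o(1)$. Then $tA+(1-t)B=\mu D$, where $D=t'A+(1-t')B_0$. Let $h=|T\setminus D|\le a+b$. Since $\mu\ge\lambda^{1-t}$,
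\begin{equation}\label{expand}
e\ge\Big(\frac{1-a}{1-b}\Big)^{1-t}(1-h)-(1-a)=ta+(1-t)b-h+O((a+b)^2).
\end{equation}
Apply Lemma \ref{holes} to $A$ and $B_0$, with weight $t'$ and with $\tau/2$ in place of $\tau$. By \eqref{h2} and \eqref{expand},
$$a\ge e\ge(1-t)(t/2)^{d-1}b-2^da-o(a+b),$$
so $b=O(a)$. Now \eqref{h1}, \eqref{expand} and the continuity of $\gamma_d$ give $e\ge(t\gamma_d(t)-o(1))a$.
\end{proof}

\subsection{Bounds for general sets}

\begin{theorem}\label{main}
For every $\epsilon>0$ there is $\delta_0=\delta_0(d,\tau,\epsilon)>0$ with the following property. If $A,B\subset\R^d$ are compact, $|A|=|B|>0$, $t\in[\tau,1-\tau]$ and $\delta\le\delta_0$, then
\begin{equation}\label{mainineq}
|tA+(1-t)B|-|A|\ge\big(t\gamma_d(t)-\epsilon\big)\,|\co(A)\setminus A|.
\end{equation}
For each $d\ge2$ and $t\in(0,1)$, the constant $t\gamma_d(t)$ cannot be replaced by a larger one.
\end{theorem}

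\begin{proof}
Normalize $|A|=|B|=1$ and put $D=tA+(1-t)B$. Fix a small $\theta>0$, to be chosen in terms of $d$, $\tau$ and $\epsilon$. The $o(1)$ terms below refer to $\delta\to0$.

We first fill the interior of $A$, as in \cite{HST22}. By \textbf{(b)}, after translating $B$ there is a convex body $K\supset A\cup B$ with $|K|=1+o(1)$. The average of $|K\cap(2x-K)|$ over $x\in K$ is $2^{-d}|K|$. So we can choose the origin such that $K_0=K\cap(-K)$ has volume at least $2^{-d}$.

If $x\in(1-t\theta)K$ and $w\in t\theta K_0$, then $x+(1-t)w$ and $x-tw$ lie in $K$. The set of $w$ for which the first point is outside $A$, or the second is outside $B$, has volume $o(1)$. Hence $(1-t\theta)K\subset D$ for small $\delta$. It follows that $A'=A\cup(1-\theta)K$ satisfies $tA'+(1-t)B=D$.

Write $|A'|=1+a_0=\lambda^d$, where $a_0=o(1)$. Put $B'=\lambda B$, $\mu=t+(1-t)/\lambda$ and $t'=t/\mu$. Then $|B'|=|A'|$ and $D=\mu D'$, where $D'=t'A'+(1-t')B'$. We claim that
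\begin{equation}\label{filled}
|D'|\ge|A'|+\big(t'\gamma_d(t')-\epsilon/2\big)\,|\co(A')\setminus A'|.
\end{equation}

For small $r>0$, choose a simplicial polytope $P$ with $A'\subset P\subset(1+\theta)K$ whose vertices are within distance $r$ of $A'$. For instance, cover $A'$ by the interiors of finitely many small cubes, put their vertices in general position, and take the convex hull. Let $A''$ be $A'$ together with the vertices of $P$. For each facet $F$ of $P$, put $T_F=\co(\{0\}\cup F)$ and $A_F=A''\cap T_F$. The set $A_F$ contains the vertices of the simplex $T_F$. It also contains $\frac{1-\theta}{1+\theta}T_F$, so
\begin{equation}\label{small}
|T_F\setminus A_F|\le2d\theta\,|T_F|.
\end{equation}

Next we cut $B'$ into matching pieces by a power diagram, following \cite{AHA98}. Let $\ell_F$ be the linear functional equal to $1$ on $F$. On $T_F$, it is the largest of these functionals. Consider the convex function
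$$(c_F)_F\mapsto\int_{B'}\max_F\big(\ell_F(x)-c_F\big)\,\d x+\sum_Fc_F|A_F|.$$
It is unchanged when a constant is added to all the $c_F$. Since every $|A_F|$ is positive, it tends to infinity with $\max c_F-\min c_F$. So it attains its minimum. There its partial derivatives vanish, which says that the compact sets
$$B_F=\{x\in B':\ell_F(x)-c_F\ge\ell_{F'}(x)-c_{F'}\mbox{ for all }F'\}$$
satisfy $|B_F|=|A_F|$. Every $x\in t'A_F+(1-t')B_F$ satisfies
$$\ell_F(x)-(1-t')c_F\ge\ell_{F'}(x)-(1-t')c_{F'}\quad\mbox{for all }F'.$$
Hence the sets $t'A_F+(1-t')B_F$ overlap only in null sets.

Choose $\theta$ so small that, by \eqref{small}, Proposition \ref{simplex} applies to every pair $(A_F,B_F)$ with error at most $\epsilon/2$, for all weights in $[\tau/2,1-\tau/2]$. Summing over $F$ gives
$$|t'A''+(1-t')B'|\ge|A'|+\big(t'\gamma_d(t')-\epsilon/2\big)\,|P\setminus A'|.$$
The set on the left lies in the $r$-neighbourhood of the compact set $D'$. Letting $r\to0$ proves \eqref{filled}.

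Finally, $\mu^d|A'|=(t\lambda+1-t)^d\ge(1+a_0)^t=1+(t-o(1))a_0$. Multiplying \eqref{filled} by $\mu^d=1+o(1)$, we get
$$\delta\ge(t-o(1))\,a_0+\big(t\gamma_d(t)-\epsilon/2-o(1)\big)\,|\co(A')\setminus A'|.$$
Since $\gamma_d(t)\le1$ and $|\co(A)\setminus A|\le a_0+|\co(A')\setminus A'|$, this proves \eqref{mainineq}.

For optimality, identify $\Delta_d$ with a simplex of volume one in $\R^{d-1}$. Let $f,g$ be as in \eqref{extremal}, and let $\bar g$ be the average of $g$. Both functions are upper semicontinuous. For small $\theta>0$, the sets
\begin{align*}
A&=\{(x,r):x\in\Delta_d,~-1\le r\le\theta f(x)\},\\
B&=\{(x,r):x\in\Delta_d,~-1\le r\le\theta(g(x)-\bar g)\}
\end{align*}
are therefore compact, and both have volume one. We have $|\co(A)\setminus A|=\theta$. The set $tA+(1-t)B$ lies below the graph of $\theta(f*_tg-(1-t)\bar g)$, so the equality case of \eqref{two} gives $\delta\le\theta t\gamma_d(t)$. Let $\theta\to0$.
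\end{proof}

\begin{remark}
Theorem \ref{main} extends to measurable sets of equal finite positive volume, with inner measure for $tA+(1-t)B$. It suffices to approximate $A$ and $B$ by compact subsets of equal volume, adding finitely many points of $A$ so that the volume of the convex hull converges as well.
\end{remark}

Theorem \ref{main} answers \textbf{(c2)}. The next two corollaries answer \textbf{(c1)} and close the gap left by \cite{HST22}.

\begin{corollary}
Let $t\in(0,1/2]$. If $\delta$ is small in terms of $d$ and $t$, then
$$\omega(A)\le\frac{2^d}d\,t^{-1}\delta\qquad\mbox{and}\qquad\omega(B)\le\frac{2^d}d\,t^{1-d}\delta.$$
More precisely, as $\delta\to0$ we have $\omega(B)\le(1+o(1))\,\delta/(d(1-t)t^{d-1})$, and this constant is optimal.
\end{corollary}

\begin{proof}
Proposition \ref{lower} gives $\gamma_d(t)>d2^{-d}$, so the bound for $A$ follows from Theorem \ref{main}. For $B$, exchange the two sets. By Example \ref{ex1}, the constant in \eqref{mainineq} becomes $(1-t)\gamma_d(1-t)=d(1-t)t^{d-1}$, which exceeds $d2^{-d}t^{d-1}$.
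\end{proof}

\begin{corollary}
Let $C>2^{d-1}/d$. If $B=A$, $t\in[\tau,1-\tau]$ and $\delta$ is small in terms of $d$, $\tau$ and $C$, then
$$|\co(A)\setminus A|\le C\tau^{-1}\,|(tA+(1-t)A)\setminus A|.$$
For $\tau=1/2$, this fails for every $C<2^{d-1}/d$.
\end{corollary}

\begin{proof}
By symmetry we may assume that $t\le1/2$. For $d\ge3$, Proposition \ref{lower} gives $t\gamma_d(t)\ge\tau d2^{1-d}$. For $d=2$, we use the weight $1-t$ instead, for which $(1-t)\gamma_2(1-t)=2t(1-t)\ge\tau$. In both cases Theorem \ref{main} gives the bound.

For the last assertion, take the set $A$ from the end of the proof of Theorem \ref{main}. The equality case of \eqref{many} with $n=2$ and $k=d-1$ gives $|\frac12(A+A)\setminus A|\le d2^{-d}|\co(A)\setminus A|$.
\end{proof}

\section{Conclusion}

The optimal constant in the linear stability of the Brunn--Minkowski inequality is determined by a rounding problem on a simplex with $d$ vertices. Integer parts give both the extremal examples and the coupling that shows them to be extremal. The mixability of the residual is what makes the two bounds agree.

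Two quantities are not determined here. We make no attempt to optimize the threshold $\delta_0$ in Theorem \ref{main}. Also, under the restriction $B=A$, we identify the best constant for an individual weight only at $t=1/2$. For other weights both summands can be anchored at vertices, and a coupling that uses this may give a larger constant.

\end{document}
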